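\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}_0}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KL}{\operatorname{KL}}

\title{Poincar\'e inequalities and entropy production\\ for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spatially homogeneous Boltzmann equation for Maxwellian molecules without angular cutoff propagates the Poincar\'e inequality uniformly in time: the Poincar\'e constant never exceeds its initial value by more than a fixed multiple of the temperature. We also show that a Poincar\'e inequality implies the linear bound between entropy and entropy production conjectured by Cercignani, which is known to fail under assumptions on moments and smoothness alone. Together, these results establish Cercignani's inequality, with a time-independent constant, along every solution whose initial datum has finite entropy and finite Poincar\'e constant. No smoothness, positivity or closeness to equilibrium is required. The entropy production bound, though not the propagation result, extends to hard spheres.
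\end{abstract}

\section{Introduction}

Write $\cP$ for the set of probability measures on $\RR^3$ with mean zero and second moment $3$, and $\gamma\in\cP$ for the standard Gaussian, or Maxwellian. We use the same symbol for a measure and its density. The relative entropy and relative Fisher information of $f\in\cP$ are
\[
H(f)=\KL(f\|\gamma)=\int \log\frac{f}{\gamma}\,df,\qquad J(f)=\int\Big|\nabla\log\frac f\gamma\Big|^2df .
\]
In a dilute gas, two particles with velocities $v,w$ collide and leave with velocities
\[
v'=\frac{v+w}2+\frac{|v-w|}2\,\sigma,\qquad w'=\frac{v+w}2-\frac{|v-w|}2\,\sigma,\qquad \sigma\in\Sp,
\]
at rate $B(v-w,\sigma)\,d\sigma$, where $d\sigma$ is the uniform probability measure. Along the corresponding Boltzmann equation, $H$ is dissipated at the rate
\begin{align}
D(f)=\frac14\iiint B\,\big(f(v')f(w')-f(v)f(w)\big)\log\frac{f(v')f(w')}{f(v)f(w)}\,d\sigma\,dv\,dw. \label{eq:D}
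\end{align}
Cercignani \cite{Cer} conjectured a linear inequality
\begin{align}
D(f)\geq \lambda\, H(f), \label{eq:Cer}
\end{align}
which would give exponential convergence to equilibrium directly from the $H$-theorem.

The conjecture is false in the generality in which it was made. For Maxwellian molecules and for hard spheres, Bobylev and Cercignani \cite{BC} showed that \eqref{eq:Cer} fails even if $\lambda$ may depend on any finite number of moments and Sobolev norms and on a Maxwellian lower bound. Nonlinear substitutes were found by Carlen and Carvalho \cite{CC}, Toscani and Villani \cite{TVent}, and Villani \cite{Vil03}. The last of these proves $D\geq\lambda_\epsilon H^{1+\epsilon}$ under strong assumptions of decay, smoothness and positivity. It also proves \eqref{eq:Cer} itself for the nonphysical kernels $B\geq c(1+|v-w|^2)$. We refer to \cite{DMV} for a survey. This leaves the question of whether, for a physical kernel, \eqref{eq:Cer} holds under a nonperturbative hypothesis \emph{which the equation propagates uniformly in time}.

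The hypothesis we study is a bound on the Poincar\'e constant $C_p(f)$, the least $C$ for which
\begin{align}
\Var_f(u)\leq C\int|\nabla u|^2\,df\qquad\text{for all }u\in C_c^\infty(\RR^3). \label{eq:PI}
\end{align}
In the central limit theorem, such a bound is known to produce linear entropy jumps. This is due to Ball, Barthe and Naor \cite{BBN} and to Johnson and Barron \cite{JB} in dimension one, and to Ball and Nguyen \cite{BN} for log-concave vectors. In that setting the hypothesis persists automatically, because $C_p$ is subadditive under convolution \cite{BU}. A solution of the Boltzmann equation, however, is a mixture over collision histories, and mixing can destroy \eqref{eq:PI} altogether; see \cite{CM}. The general estimate for mixtures in \cite{CCN} requires control of the $\chi^2$-divergence between components, which here may be mutually singular.

We prove two things. The first is that for Maxwellian molecules without cutoff, including the true inverse fifth-power force law, $C_p$ stays bounded for all time. The second is that a bound on $C_p$ implies \eqref{eq:Cer}. Together they answer the question above for this interaction. Both proofs begin by writing a collision as a random \emph{linear} map, and both then use Bessel's inequality across independent particles.

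\section{Presentation of Results}

\subsection{Uniform bounds on the Poincar\'e constant}

Let $\theta$ be the angle between $v-w$ and $\sigma$, and set $s=\sin^2(\theta/2)$. Under $d\sigma$, the variable $s$ is uniform on $[0,1]$. A kernel is \emph{Maxwellian} if $B=\beta(s)$. We always assume that
\[
\Lambda:=\int_0^1s\,\beta(s)\,ds\in(0,\infty).
\]
For $u\in C_b^2(\RR^3)$, put $\cL u(v,w)=\int\beta(s)(u(v')-u(v))\,d\sigma$, where the azimuthal angle is integrated first. A \emph{solution} of the Boltzmann equation is a weakly continuous curve $(f_t)_{t\geq0}$ in $\cP$ such that
\begin{align}
\int u\,df_t-\int u\,df_0=\int_0^t\iint \cL u\;df_\tau\,df_\tau\,d\tau\qquad\text{for all }u\in C^2_b(\RR^3). \label{eq:Boltz}
\end{align}
Each $f_0\in\cP$ is the initial value of exactly one solution \cite{TVuniq}. The equation commutes with translations and dilations, so the normalization in $\cP$ loses nothing.

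\begin{theorem}\label{thm:prop}
Suppose that $\beta$ is nonincreasing and that, for some $\alpha\in(0,1)$ and $c_0,c_1>0$,
\begin{align}
c_0\,s^{-1-\alpha}\leq\beta(s)\leq c_1\,s^{-1-\alpha},\qquad 0<s\leq1. \label{eq:kernel}
\end{align}
There is a constant $K$, depending only on $\alpha$ and $c_1/c_0$, such that every solution satisfies
\[
C_p(f_t)\leq C_p(f_0)+K\qquad\text{for all }t\geq0 .
\]
\end{theorem}

The loss is additive, and the initial datum need not have a density.

\begin{example}\label{ex:Maxwell}
The hypotheses hold for the model kernels $\beta(s)=s^{-1-\alpha}$. They also hold, with $\alpha=1/4$, for particles repelling one another with a force proportional to the inverse fifth power of their distance. The monotonicity of that kernel is verified in Remark \ref{rmk:Maxwell}.
\end{example}

\subsection{Cercignani's inequality under a spectral gap}

The next statement concerns a single density, and it applies with or without cutoff.

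\begin{theorem}\label{thm:Cer}
Let $B=\beta(s)$ with $\beta$ nonincreasing. If $f\in\cP$ and $H(f)<\infty$, then
\[
D(f)\geq\frac{\Lambda}{208\,C_p(f)}\,H(f).
\]
\end{theorem}

The examples of \cite{BC} show that $C_p(f)$ cannot be replaced here by a function of finitely many moments and Sobolev norms.

Kernels that vanish at $v=w$ can be treated if the constant is also allowed to depend on an upper bound for the entropy. Hard spheres are the case $\kappa=1$ of the following.

\begin{theorem}\label{thm:hard}
Let $B\geq B_0|v-w|^\kappa$ with $B_0>0$ and $\kappa\geq0$. If $f\in\cP$ has $H(f)<\infty$ and $R:=C_p(f)<\infty$, then
\[
D(f)\geq \frac{B_0}{CR}\,e^{-C\kappa R^2(1+H(f))}\,H(f),
\]
where $C$ is an absolute constant.
\end{theorem}

\subsubsection{Application to the trend to equilibrium}

Combining the first two theorems gives Cercignani's inequality along the flow.

\begin{corollary}\label{cor:flow}
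Let $\beta$ and $K$ be as in Theorem \ref{thm:prop}, and let $(f_t)$ be a solution with $H(f_0)<\infty$ and $C_p(f_0)<\infty$. Put $\lambda=\Lambda/\big(208(C_p(f_0)+K)\big)$. Then, for all $t\geq0$,
\[
D(f_t)\geq\lambda H(f_t),\qquad H(f_t)\leq e^{-\lambda t}H(f_0),\qquad J(f_t)\leq e^{-\lambda t}J(f_0).
\]
\end{corollary}

\begin{example}
After normalization, $f_0$ may be uniform on any bounded connected Lipschitz domain. It may also be any measurable density lying between two positive multiples of $e^{-|v|}$. The first kind of datum vanishes on an open set. The second need not be regular and has no Gaussian moment.
\end{example}

Exponential convergence in $L^1$ for Maxwellian molecules is known through Fourier methods, under moment and regularity assumptions \cite{CGT,DR}. Those results allow heavier tails and give sharper asymptotic rates. They do not give \eqref{eq:Cer}, which controls the dissipation at every instant.

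\subsubsection{Remark on the scope of the results}

We do not characterize the solutions along which \eqref{eq:Cer} holds, and we say nothing about data with $C_p(f_0)=\infty$. The proof of Theorem \ref{thm:prop} uses both the Maxwellian structure and the abundance of grazing collisions. We have not proved propagation for kernels with cutoff or for hard spheres. For those kernels, Theorems \ref{thm:Cer} and \ref{thm:hard} yield \eqref{eq:Cer} along a solution only if $C_p(f_t)$ is known to stay bounded.

\section{Proofs of main results}

For matrices, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ denote the Hilbert--Schmidt norm and inner product, and $\|\cdot\|$ denotes the operator norm. For random vectors, $\|Y\|_2^2=\EE|Y|^2$.

We use some standard facts about \eqref{eq:PI}; see \cite{BGL}. It tensorizes, it passes to weak limits, and it extends to smooth $u$ with $u,\nabla u\in L^2(f)$. It also implies exponential tails, with bounds depending only on $C_p(f)$ when $f\in\cP$. Testing with linear functions shows that if $X\sim f\in\cP$, then
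\begin{align}
1\leq\|\EE XX^T\|\leq\min\{3,\,C_p(f)\}. \label{eq:cov}
\end{align}
Finally, we need Bessel's inequality in the form
\begin{align}
\big|\EE[Y\xi^T]\big|^2\leq\|\EE\,\xi\xi^T\|\;\EE|Y|^2 \label{eq:Bessel}
\end{align}
for square-integrable random vectors $Y,\xi$ of any dimensions. To see this, put $z=\EE[Y_i\xi]$, apply Cauchy--Schwarz to $|z|^2=\EE[Y_i\,(z\cdot\xi)]$, and sum over $i$.

\subsection{Collisions as random linear maps}

For $r=\sin^2(\phi/2)$ with $\phi\in(0,\pi)$ and for $n\in\Sp$, let $O=O(r,n)$ be the rotation through the angle $\phi$ about $n$. Define
\[
a=\frac{\Id+O}2,\qquad b=\frac{\Id-O}2,\qquad P=\Id-nn^T .
\]
Then $a+b=\Id$ and $bn=b^Tn=0$. Moreover,
\begin{align}
bb^T=b^Tb=rP,\qquad aa^T=a^Ta=\Id-rP,\qquad \|a^{-1}b\|^2=\frac r{1-r}. \label{eq:ab}
\end{align}
The map $T(v,w)=(av+bw,\,bv+aw)$ fixes $v+w$ and rotates $v-w$ by $O$. It is therefore an orthogonal map of $\RR^6$, and it is the collision with $\sigma=O(v-w)/|v-w|$. We write $\EE_n$ for the average over a uniform axis $n$. If $X,X_*$ are independent with law $f\in\cP$, we write $f_O$ for the law of $aX+bX_*$. By \eqref{eq:ab}, $f_O\in\cP$.

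Collision rules with random matrix coefficients have been studied before; see, e.g., \cite{BM}. An Abel inversion shows that every monotone Maxwellian kernel is of this type.

\begin{lemma}\label{lem:rep}
Let $\beta$ be nonincreasing. Let $\mu$ be the positive measure on $(0,1]$ with $\mu((s,1])=\beta(s+)$ for $0<s<1$, and define
\[
m(r)=\frac{2\sqrt r}{\pi}\int_{(r,1]}\frac{\mu(dx)}{\sqrt{x-r}} .
\]
For every unit vector $z$, the image of $m(r)\,dr\,dn$ under $(r,n)\mapsto O(r,n)z$ is $\beta(s)\,d\sigma$, where $s=(1-z\cdot\sigma)/2$. Furthermore,
\begin{align}
\int_0^1 r\,m(r)\,dr=\frac{3\Lambda}2,\qquad \int_0^1r(1-r)\,m(r)\,dr\geq\frac\Lambda4 . \label{eq:moments}
\end{align}
\end{lemma}

\begin{proof}
Both measures are invariant under rotations about $z$, so it is enough to compare the distributions of $s$. For $\sigma=Oz$ we have $s=rU$, where $U=1-(n\cdot z)^2$ has density $1/(2\sqrt{1-u})$ on $(0,1)$. The image measure therefore has density
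\[
\int_s^1\frac{m(r)\,dr}{2\sqrt{r(r-s)}}=\frac1\pi\int_{(s,1]}\mu(dx)\int_s^x\frac{dr}{\sqrt{(x-r)(r-s)}}=\beta(s+).
\]
Since $\EE U=2/3$ and $\EE U^2=8/15$, it follows that $\int rm=\frac32\Lambda$ and $\int r^2m=\frac{15}8\int s^2\beta$. The function $\beta$ is a superposition of indicators of intervals $(0,x)$ with $x\leq1$, so $\int s^2\beta\leq\frac23\Lambda$. This gives \eqref{eq:moments}.
\end{proof}

The singularity of the kernel enters through the next lemma. It gives a Poincar\'e inequality for the collision parameters, with a weight that vanishes at both ends of the range of $r$. For $\epsilon\in(0,1)$, define $h=h(\epsilon)$ by $1/h=\int_\epsilon^1m$. Let $\nu_\epsilon$ be the probability measure $h\,m(r)\,dr\,dn$ on $[\epsilon,1)\times\Sp$.

\begin{lemma}\label{lem:Hardy}
Under the hypotheses of Theorem \ref{thm:prop}, there is $K_0=K_0(\alpha,c_1/c_0)$ such that, for all $\epsilon$ and all bounded smooth $u$,
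\[
\Var_{\nu_\epsilon}(u)\leq\int\Big(4K_0^2\,\big(r(1-r)\partial_ru\big)^2+\frac12|\nabla_nu|^2\Big)d\nu_\epsilon .
\]
\end{lemma}

\begin{proof}
Put $\bar m(r)=\int_r^1m$. We use twice that $x-r\leq x(1-r)$ for $r<x\leq1$. First, by Fubini's theorem,
\[
\bar m(r)\leq\frac4\pi\int_{(r,1]}\sqrt{x(x-r)}\,\mu(dx)\leq\frac4\pi\sqrt{1-r}\int_{(r,1]}x\,\mu(dx)\leq\frac{4c_1}\pi\Big(1+\frac1\alpha\Big)r^{-\alpha}\sqrt{1-r}.
\]
The last step uses $\int_{(r,1]}x\,\mu(dx)=r\beta(r+)+\int_r^1\beta$.

Next let $L=2c_1/c_0$. By \eqref{eq:kernel}, the set $(r,Lr]\cap(0,1]$ has $\mu$-measure at least $\frac12c_0r^{-1-\alpha}$. Hence
\[
m(r)\geq\frac{2}{\pi\sqrt{1-r}}\int_{(r,1]}\sqrt{\frac rx}\,\mu(dx)\geq\frac{c_0\,r^{-1-\alpha}}{\pi\sqrt{L(1-r)}} .
\]
Thus $\bar m(r)\leq K_0\,r(1-r)m(r)$ with $K_0=2(1+1/\alpha)L^{3/2}$.

If $u$ is a bounded smooth function of $r$ with $u(\epsilon)=0$, integration by parts now gives
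\[
\int_\epsilon^1u^2m\leq2\int_\epsilon^1|uu'|\,\bar m\leq2K_0\Big(\int_\epsilon^1u^2m\Big)^{1/2}\Big(\int_\epsilon^1\big(r(1-r)u'\big)^2m\Big)^{1/2}.
\]
This proves the lemma for functions of $r$ alone. The general case follows by tensorizing with the Poincar\'e inequality on $\Sp$, whose constant is $1/2$.
\end{proof}

\begin{remark}\label{rmk:Maxwell}
We check the claim of Example \ref{ex:Maxwell}. Let $\chi=(\pi-\theta)/2$, so that $s=\cos^2\chi$. Let $x$ be the squared impact parameter in suitable units. The kernel is proportional to $|dx/ds|$. Maxwell's formula \cite{Max} states that
\[
x=\cot2\psi,\qquad\chi=\sqrt{\cos2\psi}\;\mathbf K(\sin\psi),\qquad0<\psi<\pi/4,
\]
where $\mathbf K$ is the complete elliptic integral of the first kind. Clausen's identity gives
\[
\big(2\mathbf K(\sin\psi)/\pi\big)^2=\sum_{j\geq0}p_j^3\sin^{2j}2\psi,\qquad p_j=4^{-j}\binom{2j}j .
\]
The $p_j$ are the moments of the arcsine law on $[0,1]$, and $\sum p_jy^j=(1-y)^{-1/2}$. So, if $W$ is a product of two independent arcsine variables, then
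\[
\chi^2=\frac{\pi^2}4\,\EE\,\frac x{\sqrt{x^2+1-W}} .
\]
This is an increasing concave function of $x$. Its slope at $0$ is finite because $\sum p_j^3<\infty$. Since $y\mapsto\cos^2\sqrt y$ is decreasing and convex on $[0,\pi^2/4]$, the variable $s$ is a decreasing convex function of $x$. Hence $\beta$ is nonincreasing and $\beta(1)>0$. The classical asymptotic $\beta\sim c\,\theta^{-5/2}$ as $\theta\to0$ (see \cite{Vil02}) then gives \eqref{eq:kernel} with $\alpha=1/4$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:prop}}

Following McKean \cite{McK}, we record collision histories on trees. Attach parameters $(r_e,n_e)$ to each internal node $e$ of the complete binary tree of depth $k$. Define a $3\times(3\cdot2^k)$ matrix $A$ recursively: $A=\Id$ when $k=0$, and otherwise
\[
A=[\,aA_1,\ bA_2\,].
\]
Here $a,b$ come from the root, and $A_1,A_2$ from the two subtrees. By \eqref{eq:ab}, $AA^T=\Id$.

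The main estimate is that $A$ is a Lipschitz function of all its parameters, uniformly in the depth, for exactly the weights that appear in Lemma \ref{lem:Hardy}.

\begin{lemma}\label{lem:tree}
Let $M$ be a fixed matrix of the same size as $A$, and let $\ell=\langle M,A\rangle$. At every value of the parameters,
\[
\sum_e\big(r_e(1-r_e)\partial_{r_e}\ell\big)^2\leq\frac12|M|^2,\qquad\sum_e|\nabla_{n_e}\ell|^2\leq16\,|M|^2 .
\]
\end{lemma}

\begin{proof}
Define
\[
\cR(M,A)=|M(\Id-A^TA)|^2=|M|^2-|MA^T|^2 .
\]
We argue by induction on $k$, with the second bound strengthened to $8|M|^2+8\cR(M,A)$. There is nothing to prove for $k=0$.

For $k\geq1$, split $M=[M_1,M_2]$. Let $N_i=M_iA_i^T$, and put
\[
W=N_1b^T+N_2a^T,\qquad E_1=|b^TN_1|^2+|a^TN_2|^2,\qquad E_2=|W|^2 .
\]
Since $\ell=\langle a^TM_1,A_1\rangle+\langle b^TM_2,A_2\rangle$, the induction hypothesis applies to the subtrees with the matrices $a^TM_1$ and $b^TM_2$. We first find how much this leaves for the root. From $aa^T+bb^T=\Id$ and $\|A_i\|=1$, we get
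\begin{align}
|M|^2\geq|a^TM_1|^2+|b^TM_2|^2+E_1 . \label{eq:budget1}
\end{align}
Also $MA^T=N_1a^T+N_2b^T$, so orthogonality of $T$ gives $|N_1|^2+|N_2|^2=|MA^T|^2+E_2$. Since $a$ and $b$ are contractions,
\begin{align}
\cR(M,A)=\cR(M_1,A_1)+\cR(M_2,A_2)+E_2\geq\cR(a^TM_1,A_1)+\cR(b^TM_2,A_2)+E_2 . \label{eq:budget2}
\end{align}
By \eqref{eq:budget1} and \eqref{eq:budget2}, it suffices to show that the derivatives at the root satisfy
\begin{align}
\big(r(1-r)\partial_r\ell\big)^2\leq\tfrac12E_1,\qquad|\nabla_n\ell|^2\leq8(E_1+E_2). \label{eq:root}
\end{align}

As a function of the root parameters, $\ell=\text{const}+\frac12\langle N,O\rangle$ with $N=N_1-N_2$. The matrix $\partial_\phi O$ has range in $n^\perp$ and Hilbert--Schmidt norm $\sqrt2$, so $|\partial_\phi\ell|\leq|PN|/\sqrt2$. We have $r(1-r)\partial_r=\sqrt{r(1-r)}\,\partial_\phi$, and \eqref{eq:ab} gives
\[
\sqrt{r(1-r)}\,|PN|\leq\sqrt{1-r}\,|b^TN_1|+\sqrt r\,|a^TN_2|\leq\sqrt{E_1}.
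\]
This is the first inequality in \eqref{eq:root}.

For the second, let $z\perp n$ be a unit vector. Moving $n$ in the direction $z$ conjugates $O$ by the rotations generated by $\Omega=zn^T-nz^T$. The derivative of $O$ is thus $\Omega O-O\Omega=2(nz^Tb+bzn^T)$, and the derivative of $\ell$ is $n^TNb^Tz+z^Tb^TNn$. Therefore
\[
|\nabla_n\ell|\leq|n^TNb^T|+|b^TNn| .
\]
Since $Nb^T=W-N_2$ and $n^TN_2=n^Ta^TN_2$, the first term is at most $\sqrt{E_2}+\sqrt{E_1}$. Since $N_2n=Wn$, the second is at most $|b^TN_1|+|W|\leq\sqrt{E_1}+\sqrt{E_2}$. This proves \eqref{eq:root}.
\end{proof}

We now combine the two lemmas through a variance decomposition. The step of bounding the projections of $\nabla u$ onto independent summands simultaneously is also used by Courtade \cite{Cou} to estimate Poincar\'e constants of convolutions. We need only its linear form \eqref{eq:Bessel}.

\begin{proof}[Proof of Theorem \ref{thm:prop}]
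We may assume $R:=C_p(f_0)<\infty$. Fix $\epsilon$, and define a sequence in $\cP$ by
\begin{align}
g_0=f_0,\qquad g_{k+1}=\int(g_k)_O\,d\nu_\epsilon . \label{eq:scheme}
\end{align}
Then $g_k$ is the law of $A\xi$. Here $\xi\sim f_0^{\otimes2^k}$, and the parameters of $A$ are i.i.d.\ with law $\nu_\epsilon$, independently of $\xi$.

Let $u\in C_c^\infty(\RR^3)$ and $\Psi(A)=\EE[u(A\xi)\,|\,A]$. We have
\[
\Var_{g_k}(u)=\EE\Var\big(u(A\xi)\,|\,A\big)+\Var\Psi(A).
\]
By tensorization and $AA^T=\Id$, the first term is at most $R\,\EE|\nabla u(A\xi)|^2$.

For the second term, the gradient of $\Psi$ with respect to the entries of $A$ is the matrix $M(A)=\EE[\nabla u(A\xi)\,\xi^T\,|\,A]$. The blocks of $\xi$ are independent and centered, so $\|\EE\,\xi\xi^T\|\leq3$. By \eqref{eq:Bessel},
\[
|M(A)|^2\leq3\,\EE\big[|\nabla u(A\xi)|^2\,\big|\,A\big].
\]
Tensorize Lemma \ref{lem:Hardy} over the nodes of the tree. At each value of the parameters, apply the chain rule and Lemma \ref{lem:tree} with $M=M(A)$. This gives
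\[
\Var\Psi(A)\leq(2K_0^2+8)\,\EE|M(A)|^2 .
\]
With $K=6K_0^2+24$, we conclude that
\begin{align}
C_p(g_k)\leq R+K\qquad\text{for all $k$ and $\epsilon$}. \label{eq:discrete}
\end{align}

It remains to let $\epsilon\to0$. Note that $h\to0$, because $\int m=\int\beta=\infty$. For $u\in C_b^2$, definition \eqref{eq:scheme} says that
\begin{align}
\int u\,d(g_{k+1}-g_k)=h\iint\cL_\epsilon u\,dg_k\,dg_k,\qquad\cL_\epsilon u=\int_\epsilon^1\EE_n\big[u(av+bw)-u(v)\big]\,m(r)\,dr. \label{eq:Euler}
\end{align}
We have $av+bw-v=-b(v-w)$, $\EE_nb=\frac23r\,\Id$ and $\|b\|^2=r$. Taylor's formula therefore bounds the average in \eqref{eq:Euler} by $C_u\,r\,(1+|v-w|^2)$ in absolute value. By Lemma \ref{lem:rep}, the function $\cL u$ is continuous with at most quadratic growth, and
\[
|\cL_\epsilon u-\cL u|\leq C_u\,(1+|v-w|^2)\int_0^\epsilon r\,m(r)\,dr .
\]
By \eqref{eq:discrete}, the $g_k$ have uniformly bounded fourth moments. By \eqref{eq:Euler}, $\int u\,dg_k$ changes by $O(h)$ at each step. The Arzel\`a--Ascoli argument gives a sequence $\epsilon\to0$ along which $g_{\lfloor t/h\rfloor}$ converges weakly for every $t$, and the limit is a weakly continuous curve in $\cP$. The fourth moment bound lets us pass to the limit in the sum of \eqref{eq:Euler} over $k$, so this curve satisfies \eqref{eq:Boltz}. By uniqueness it is $(f_t)$. Since \eqref{eq:discrete} passes to weak limits, the theorem follows.
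\end{proof}

\subsection{Proof of Theorems \ref{thm:Cer} and \ref{thm:hard}}

Both theorems follow from an estimate for a single rotation angle.

\begin{lemma}\label{lem:jump}
Let $f\in\cP$ with $C_p(f)\leq R<\infty$. For every $r\in(0,1)$,
\[
\EE_nJ(f_O)\leq\Big(1-\frac{r(1-r)}{52R}\Big)J(f),\qquad\EE_nH(f_O)\leq\Big(1-\frac{r(1-r)}{52R}\Big)H(f).
\]
\end{lemma}

\begin{remark}
The proof adapts the projection argument of Johnson and Barron \cite{JB} to matrix coefficients. A collision leaves the direction $n$ untouched, and $f$ need not be isotropic; averaging over $n$ deals with both points. The passage from $J$ to $H$ along the Ornstein--Uhlenbeck semigroup was brought into kinetic theory by Carlen and Carvalho \cite{CC}.
\end{remark}

\begin{proof}
Suppose first that $f$ is a convolution with a Gaussian of covariance $c\,\Id$, $c>0$. By \eqref{eq:ab}, so is $f_O$. The scores $\rho=-\nabla\log f$ and $\zeta=-\nabla\log f_O$ are then smooth, and they and their Jacobians grow at most polynomially. Since all moments are finite, the integrations by parts below are justified.

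Let $X,X_*$ be independent with law $f$, and let $Y=aX+bX_*$. Define
\[
\cI=\EE\,\rho(X)\rho(X)^T,\qquad\cI'=\EE\,\zeta(Y)\zeta(Y)^T=\EE\,\nabla\zeta(Y),\qquad\iota=\|\cI\|,\qquad j=\tfrac13\Tr\cI .
\]
Since $\EE\,\rho(X)\cdot X=\EE|X|^2=3$, we have $J(f)=3(j-1)$. Hence $1\leq j\leq\iota\leq3j$, and
\begin{align}
\|\rho(X)-jX\|_2^2=3j(j-1)=j\,J(f). \label{eq:jJ}
\end{align}
Integration by parts and \eqref{eq:ab} give $\zeta(Y)=\EE[a\rho(X)+b\rho(X_*)\,|\,Y]$. So the residual $Z=\zeta(Y)-a\rho(X)-b\rho(X_*)$ satisfies
\[
\Delta^2:=\EE|Z|^2=\Tr\cI-\Tr\cI'=J(f)-J(f_O).
\]

Put $p(w)=\EE\,\zeta(aX+bw)$ and $G(w)=\EE\,\nabla\zeta(aX+bw)$. Then $\nabla p=Gb$, $\EE\,p(X_*)=0$ and $\EE\,G(X_*)=\cI'$. Integrating by parts again,
\[
\EE[Z\rho(X)^T\,|\,X_*]=G(X_*)a-a\cI,\qquad\EE[Z\rho(X_*)^T]=\cI'b-b\cI .
\]
Apply \eqref{eq:Bessel} to each identity, conditionally on $X_*$ in the first case. We obtain
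\begin{align}
\EE|(G(X_*)-\cI')a|^2+|\cI'a-a\cI|^2\leq\iota\Delta^2,\qquad|\cI'b-b\cI|^2\leq\iota\Delta^2 . \label{eq:proj}
\end{align}

We first deduce that $\rho$ is nearly linear. There are three estimates:
\begin{align*}
\|b\rho(X_*)-p(X_*)\|_2^2&=\|\EE[Z\,|\,X_*]\|_2^2\leq\Delta^2,\\
\|p(X_*)-\cI'bX_*\|_2^2&\leq R\,\EE|(G(X_*)-\cI')b|^2\leq\frac r{1-r}\,R\iota\Delta^2,\\
\|(\cI'b-b\cI)X_*\|_2^2&\leq R\iota\Delta^2 .
\end{align*}
The second is the Poincar\'e inequality followed by \eqref{eq:ab} and \eqref{eq:proj}. The third uses \eqref{eq:cov} and \eqref{eq:proj}. Since $R\iota\geq1$ and $2\sqrt{1-r}+\sqrt r\leq\sqrt5$, the triangle inequality gives
\[
(1-r)\,\|b(\rho(X)-\cI X)\|_2^2\leq5R\iota\Delta^2 .
\]
For any vector $z$ we have $\EE_n|bz|^2=\frac23r|z|^2$. Therefore
\begin{align}
r(1-r)\,\|\rho(X)-\cI X\|_2^2\leq\tfrac{15}2\,R\iota\,\EE_n\Delta^2 . \label{eq:linear}
\end{align}

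We next show that $\cI$ is nearly scalar. Since $a+b=\Id$ and $a-b=O$, the bounds \eqref{eq:proj} imply that $|\cI'-\cI|$ and $|\cI'O-O\cI|$ are each at most $2\sqrt\iota\,\Delta$. Hence $|\cI-O\cI O^T|^2\leq16\iota\Delta^2$. Rotations act irreducibly on the five-dimensional space of traceless symmetric matrices, with character
\[
1+2\cos\phi+2\cos2\phi=5-20r+16r^2 .
\]
By Schur's lemma, the average over $n$ acts on this space as the scalar $1-4r+\frac{16}5r^2$. It follows that
\[
\EE_n|\cI-O\cI O^T|^2=8r\big(1-\tfrac45r\big)\,|\cI-j\Id|^2 .
\]
Using \eqref{eq:cov} once more, we get
\begin{align}
r(1-r)\,\|\cI X-jX\|_2^2\leq2R\iota\,\EE_n\Delta^2 . \label{eq:scalar}
\end{align}

Now combine \eqref{eq:jJ}, \eqref{eq:linear}, \eqref{eq:scalar} and $\iota\leq3j$:
\[
r(1-r)J(f)\leq3\Big(\sqrt{15/2}+\sqrt2\Big)^2R\;\EE_n\Delta^2\leq52R\;\EE_n\Delta^2 .
\]
This is the claim for $J$ in the regular case.

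For general $f$, let $f^\tau$ be the law of $e^{-\tau}X+\sqrt{1-e^{-2\tau}}\,V$, where $V\sim\gamma$ is independent of $X$. Subadditivity of the Poincar\'e constant \cite{BU} gives $C_p(f^\tau)\leq e^{-2\tau}R+1-e^{-2\tau}\leq R$. By \eqref{eq:ab}, $(f^\tau)_O=(f_O)^\tau$. The claim for $J$ follows by letting $\tau\to0$, using $J(f^\tau)\leq J(f)$, lower semicontinuity of $J$ and Fatou's lemma. The claim for $H$ follows by integrating over $\tau$, using de Bruijn's identity $H(f)=\int_0^\infty J(f^\tau)\,d\tau$ (see \cite{BGL,CC}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Cer}]
We may assume $R=C_p(f)<\infty$. Let $F=f\otimes f$, and let $F_O=F\circ T^{-1}$ be its image under $T$. Replacing $n$ by $-n$ replaces $T$ by $T^{-1}$. The integrand in \eqref{eq:D} is nonnegative, so Lemma \ref{lem:rep} gives
\[
D(f)=\frac12\int_0^1\EE_n\KL(F_O\|F)\,m(r)\,dr .
\]
Both marginals of $F_O$ equal $f_O$, and $\KL(F_O\|\gamma\otimes\gamma)=2H(f)$ because $T$ is orthogonal. Relative entropy with respect to a product measure is smallest at the product of the marginals. Hence, for every probability measure $q$ on $\RR^3$,
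\begin{align}
\KL(F_O\|q\otimes q)\geq\KL(F_O\|f_O\otimes f_O)=2H(f)-2H(f_O). \label{eq:MI}
\end{align}
Take $q=f$, and apply Lemma \ref{lem:jump} and \eqref{eq:moments}:
\[
D(f)\geq\frac{H(f)}{52R}\int_0^1r(1-r)m(r)\,dr\geq\frac{\Lambda}{208R}\,H(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Return to the scheme \eqref{eq:scheme}. By convexity of $H$, Lemma \ref{lem:jump} and \eqref{eq:discrete},
\[
H(g_{k+1})\leq\Big(1-\frac h{52(C_p(f_0)+K)}\int_\epsilon^1r(1-r)m(r)\,dr\Big)H(g_k).
\]
Iterate $\lfloor t/h\rfloor$ times and let $\epsilon\to0$. Lower semicontinuity and \eqref{eq:moments} give $H(f_t)\leq e^{-\lambda t}H(f_0)$. The same argument applies to $J$. In particular $H(f_t)$ is finite, so Theorems \ref{thm:prop} and \ref{thm:Cer} give $D(f_t)\geq\lambda H(f_t)$.
\end{proof}

For the last theorem we discard collisions with small relative velocity. The freedom to choose $q$ in \eqref{eq:MI} lets us do this without a lower bound on $f$.

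\begin{proof}[Proof of Theorem \ref{thm:hard}]
Write $H=H(f)$, and let $C$ denote absolute constants. Define the nonnegative functions
\[
d(x,y)=x\log(x/y)-x+y,\qquad\Phi(x)=d(x,1).
\]
Fix $\eta\in(0,1/2]$, and put $L=2\log(1/\eta)\geq1$. We need two elementary inequalities:
\begin{align}
\Phi(xy)&\leq(1+2y)\Phi(x)+(1+2x)\Phi(y)&&\text{for }x,y\geq0, \label{eq:el1}\\
d(x,y)&\leq CL\,\big(\Phi(x)+\Phi(y)\big)&&\text{for }x\geq0,\ y\geq\eta^2. \label{eq:el2}
\end{align}
For \eqref{eq:el1}, start from $\Phi(xy)=y\Phi(x)+x\Phi(y)+(x-1)(y-1)$. Since $\Phi(x)\geq(x-1)^2/(2+2x)$, the AM--GM inequality bounds the last term by $(1+y)\Phi(x)+(1+x)\Phi(y)$.

For \eqref{eq:el2}, write $d(x,y)=\Phi(x)+(1-x)\log y+(y-1-\log y)$. For $z\leq1$, Young's inequality gives $(x-1)z\leq\Phi(x)+e^z-1-z\leq\Phi(x)+z^2$. Taking $z=-L^{-1}\log y$, we find
\[
d(x,y)\leq(1+L)\Phi(x)+L^{-1}\log^2y+(y-1-\log y).
\]
If $y\geq1/2$, the last two terms are at most $C\Phi(y)$. If $\eta^2\leq y<1/2$, they are at most $2L$, while $\Phi(y)\geq\Phi(1/2)>0$. This proves \eqref{eq:el2}.

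All integrals over $\RR^6$ below are taken against $\gamma\otimes\gamma$. Let $g=df/d\gamma$ and $\tilde g=(1-\eta)g+\eta$, and put
\[
G=g\otimes g,\qquad G'=G\circ T^{-1},\qquad\tilde G=\tilde g\otimes\tilde g .
\]
Let $\delta=e^{-(1+H)/\eta}$ and $\cN=\{|v-w|<\delta\}$. The set $\cN$ is invariant under $T$.

Any ball $E$ of radius $\delta$ has $\gamma(E)\leq\delta\leq\eta$. The entropy inequality $f(E)\log(1/\gamma(E))\leq H+\log2$ shows that $f(E)\leq\eta$ as well. So \eqref{eq:el1} gives $\int_\cN\Phi(G')=\int_\cN\Phi(G)\leq6\eta H$. The same bound holds for $\tilde G$, since $\int\Phi(\tilde g)\,d\gamma\leq H$ by convexity. As $\tilde G\geq\eta^2$, inequality \eqref{eq:el2} yields
\begin{align}
\int_\cN d(G',\tilde G)\leq CL\eta H . \label{eq:near}
\end{align}

Next, write $\tilde G=(1-\eta')G+\eta'V$ with $\eta'=2\eta-\eta^2$. Here $V$ is a convex combination of $g\otimes1$, $1\otimes g$ and $1$, so $\int\Phi(V)\leq H$. Also $V\geq\eta^2/\eta'\geq\eta^2$ and $\int\Phi(G')=2H$. By convexity of $d$ in its second argument and by \eqref{eq:el2},
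\begin{align}
\int_{\cN^c}d(G',\tilde G)\leq\int_{\cN^c}d(G',G)+\eta'\int d(G',V)\leq\int_{\cN^c}d(G',G)+CL\eta H . \label{eq:far}
\end{align}

Apply \eqref{eq:MI} with $q=\tilde g\gamma$, and insert \eqref{eq:near} and \eqref{eq:far}. Average over $O$ with the probability measure that Lemma \ref{lem:rep} associates with $\beta\equiv1$, for which $\Lambda=1/2$. By Lemma \ref{lem:jump} and \eqref{eq:moments},
\[
\frac H{208R}\leq\EE\int_{\cN^c}d(G',G)+CL\eta H .
\]
Since $L\eta\leq2\sqrt\eta$, the choice $\eta=c/R^2$ with a small absolute constant $c$ makes the last term at most $H/(416R)$. Finally, $(x-y)\log(x/y)\geq d(x,y)$, and $B\geq B_0\delta^\kappa$ on $\cN^c$. By Lemma \ref{lem:rep},
\[
D(f)\geq\frac{B_0\delta^\kappa}4\,\EE\int_{\cN^c}d(G',G)\geq\frac{B_0\delta^\kappa}{1664R}\,H .
\]
Substituting $\delta=e^{-R^2(1+H)/c}$ gives the theorem.
\end{proof}

\end{document}
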